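\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amstext,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Singularities without proper invariant sets]{Singularities of holomorphic foliations without proper invariant sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge3$ we construct a polynomial vector field on $\C^n$ with an isolated singularity at the origin, such that every closed invariant set accumulating at the origin is a neighborhood of it. There are arbitrarily small punctured neighborhoods of the singularity on which the foliation is minimal and ergodic. These properties depend only on a finite jet of the vector field.
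\end{abstract}

\maketitle

Let $X$ be a holomorphic vector field on an open neighborhood $V$ of $0\in\C^n$, vanishing only at $0$, and let $\F$ be the foliation that it defines on $V$. A subset $\I\subset V$ is \emph{invariant} if $\I\setminus\{0\}$ is a union of leaves. It \emph{accumulates at $0$} if $0$ belongs to the closure of $\I\setminus\{0\}$.

When $n=2$ there is always a small closed set of this kind. Camacho and Sad \cite{CS} proved the existence of a \emph{separatrix}, an invariant analytic curve through $0$. Camacho and Rosas \cite{CR} proved that each closed invariant set accumulating at $0$ contains a separatrix or a \emph{nodal separator}, that is, a real hypersurface which takes the form $|y|=c|x|^\lambda$ after resolution.

For $n\ge3$ separatrices need not exist. The first examples are due to G\'omez-Mont and Luengo \cite{GL} for $n=3$ (see also \cite{O}), and to Luengo and Olivares \cite{LO} for $n\ge4$. These results concern analytic curves. They leave open the possibility that some larger or less regular object, such as an invariant surface, a real hypersurface or a lamination, always takes the place of the separatrix. We show that there is no such object: the existence theorem fails in the class of all closed sets.

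\begin{thm}\label{main}
For every $n\ge3$ there are a polynomial vector field $X^*$ on $\C^n$ and an integer $d$ with the following property. Let $X$ be a germ of holomorphic vector field with the same $d$-jet at $0$ as $X^*$. Then $0$ is an isolated zero of $X$. If $V$ is any open neighborhood of $0$ on which $X$ is defined and has no other zero, then every closed invariant subset of $V$ which accumulates at $0$ is a neighborhood of $0$.
\end{thm}

The leaves of these foliations can be described more precisely.

\begin{thm}\label{main2}
Let $X$ and $V$ be as in Theorem \ref{main}, and let $U\subset V$ be the union of the leaves which accumulate at $0$. Then:
\begin{enumerate}
\item $U\cup\{0\}$ is an open neighborhood of $0$;
\item every leaf contained in $U$ is dense in $U$;
\item every measurable invariant subset of $U$ has zero or full Lebesgue measure in $U$.
\end{enumerate}
\end{thm}

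Foliations of projective spaces with all leaves dense were constructed by Loray and Rebelo \cite{LR}. There density is a global property: the leaves may leave a neighborhood of a singularity and come back, and local separatrices do not prevent it. In Theorem \ref{main2} the leaves are confined to $V$, which can be taken as small as we please. We refer to \cite{RR} for a survey of the local theory in dimension at least three.

\begin{rem}
The conclusion of Theorem \ref{main} cannot hold on an open set of vector fields, since a generic perturbation splits the singularity into hyperbolic ones, and these have separatrices. The theorem shows that it holds on a set of germs of finite codimension. Our proof gives no explicit value for $d$.
\end{rem}

The proof has three ingredients. First we construct a weighted homogeneous vector field for which every singularity on the exceptional divisor is resonant. The use of non-semisimple singularities of the divisor to exclude separatrices goes back to \cite{GL}. Here we must also keep control of the global dynamics on the divisor, and we do so by proving that certain ratios of eigenvalues are algebraically independent. Next we show that every closed invariant set descends along an invariant flag of the divisor until it reaches a fixed line. Finally we apply to the holonomy of this line the renormalization argument of Khudai-Verenov and Ilyashenko (see \cite{IY}, and \cite{LR} for higher dimensions). In the last section we record a weak form of the theorem of \cite{CR} which does hold in all dimensions.

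\section{A weighted homogeneous model and its singularities}

Throughout the paper we put
\[
m=n-2\ge1,\qquad N=(m+1)(m+5),\qquad \kappa=N-1,\qquad w_j=1+j\kappa .
\]
Given complex numbers $a_i$ and $g_{ji}$, with $1\le i\le N$ and $0\le j\le m$, define
\[
A(b)=\prod_{i}(b-a_i),\qquad G_j(b)=-w_j\prod_{i}(b-g_{ji}),\qquad F(b)=b\,G_0(b).
\]
Then $B=F+bA$ has degree at most $N$, and $\beta_j=G_j+w_jA$ has degree at most $\kappa$. Give the coordinates $(x,y,u_1,\dots,u_m)$ of $\C^n$ the weights $(1,1,w_1,\dots,w_m)$. Let $X_0$ be the polynomial vector field
\[
\dot x=x^NA(y/x),\qquad \dot y=x^NB(y/x)+u_1,\qquad
\dot u_j=x^\kappa\beta_j(y/x)\,u_j+u_{j+1},
\]
where $u_{m+1}=0$. It is weighted homogeneous of degree $\kappa$. Its orbits project onto the leaves of a foliation $\G$ of the weighted projective space
\[
D=\mathbb P(1,1,w_1,\dots,w_m),
\]
which we call the \emph{divisor}. The singular points of $\G$ are those where $X_0$ is a multiple of the weighted Euler field $\mathcal E$. The subspaces $D_l=\{u_{l+1}=\dots=u_m=0\}$ form an invariant flag
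\[
\mathbb P^1\simeq D_0\subset D_1\subset\dots\subset D_m=D.
\]
If $X_0$ is a multiple of $\mathcal E$ at a point with $x=0$, we obtain successively $y=0$, $u_1=0,\dots,u_m=0$. So $\G$ has no singular point on $\{x=0\}$. In the same way, no leaf of $\G$ is contained in $\{x=0\}$.

We call a germ $X$ \emph{admissible} if $X=X_0+X_1+X_2+\cdots$, where $X_k$ is weighted homogeneous of degree $\kappa+k$. In the chart
\[
x=\xi,\qquad y=\xi b,\qquad u_j=\xi^{w_j}v_j
\]
of the weighted blow-up, $\xi^{-\kappa}X$ is the holomorphic vector field
\begin{equation}\label{chart}
\begin{aligned}
\dot\xi&=\xi\,(A(b)+O(\xi)),\\
\dot b&=F(b)+v_1+O(\xi),\\
\dot v_j&=G_j(b)v_j+v_{j+1}+O(\xi),\qquad v_{m+1}=0.
\end{aligned}
\end{equation}
The hyperplane $\{\xi=0\}$ is identified with the affine part $\{x\ne0\}$ of $D$, and there \eqref{chart} defines $\G$.

Suppose that the numbers $0,a_i,g_{ji}$ are distinct. Put
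\[
Q_0=b,\qquad Q_1=-F,\qquad Q_{l+1}=-G_lQ_l\quad(1\le l\le m).
\]
The singular points of $\G$ are given by $v_l=Q_l(b)$ and $Q_{m+1}(b)=0$. Thus there is one point $p_{ji}$ with $b=g_{ji}$ for each pair $(j,i)$, and one more point $p_*$ with $b=0$. The \emph{level} of a singular point is the least $j$ such that it belongs to $D_j$. The point $p_{ji}$ has level $j$, and $p_*$ has level $0$.

At a singular point, \eqref{chart} has the eigenvalue $\mu=A(b)\ne0$ transversely to $D$. In particular $X_0$ vanishes only at the origin. By rescaling, every admissible germ has an isolated zero.

By the \emph{eigenvalues} of a singular point $p$ we mean the remaining $m+1$ eigenvalues. If $p$ has level $j$, they are the \emph{normal} eigenvalues $G_l(b)$, $j<l\le m$, and the $j+1$ \emph{internal} eigenvalues, those of the restriction to $D_j$. The latter are the roots of
\begin{equation}\label{charpol}
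\chi_j(\lambda)=\sum_{l=0}^{j}\lambda\,Q_l'\prod_{l<i\le j}(\lambda-G_i)+Q_{j+1}',
\end{equation}
with all coefficients evaluated at $p$. Indeed, write an eigenvector as $(1,Q_1'+e_1,\dots,Q_j'+e_j)$. The eigenvector equations become $e_1=\lambda$, $e_{l+1}=(\lambda-G_l)e_l+\lambda Q_l'$ and $Q'_{j+1}+e_{j+1}=0$.

We \emph{mark} one eigenvalue at each singular point $p$. If the level is less than $m$, the marked eigenvalue is $G_m(b)$. At level $m$ it is an internal eigenvalue, to be chosen below. We denote by $k_p$ the quotient of the marked eigenvalue by $\mu$.

\begin{prop}\label{choice}
The numbers $a_i,g_{ji}$ and the marked eigenvalues can be chosen so that:
\begin{enumerate}
\item the numbers $0,a_i,g_{ji}$ are distinct, and the eigenvalues of each singular point are distinct and nonzero;
\item every $k_p$ is a positive integer, and $\lambda/\mu\notin\R$ for every unmarked eigenvalue $\lambda$;
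\item if $p\in D_{l-1}$ is singular and $\lambda$ is an eigenvalue at $p$ of the restriction to $D_{l-1}$, then $\lambda/G_l(p)\notin\R$;
\item at each root of $F$ we have $(G_j-G_{j+1})/F'\notin\Z$ for $1\le j<m$;
\item the values of $(G_1,\dots,G_m,A)/F'$ at the roots of $F$, together with $\Z^{m+1}$, generate a dense subgroup of $\C^{m+1}$;
\item no polynomial $v$ of degree $N$ or $N+1$ dividing $F$ satisfies $(F+v)v'=G_1v$.
\end{enumerate}
\end{prop}

We will not solve the equations $k_p\in\Z_{>0}$. We prove instead that the $k_p$ are algebraically independent, and use the Zariski density of the positive integers. Independence can be checked anywhere in the parameter space. We check it where the roots are gathered in $N$ small clusters.

\subsection{The model of a cluster}
Let $s=(s_0,\dots,s_m)$ have distinct nonzero entries. Let $W=(W_0,\dots,W_m)$ be close to $w=(w_0,\dots,w_m)$, and let $t$ and $\eta$ be small. Writing $b=1+t\zeta$, consider the functions
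\begin{equation}\label{model}
A=t\zeta e^{\eta\zeta},\qquad G_l=-tW_l(\zeta-s_l)e^{\eta\zeta},\qquad F=bG_0 .
\end{equation}
The corresponding system has one singular point of level $j$ at $\zeta=s_j$, and \eqref{charpol} applies to it.

At $t=0$ we have $\chi_j(\lambda)=\lambda^j(\lambda-F')$ with $F'\neq0$. Hence one internal eigenvalue is \emph{large}, equal to $F'+O(t)$, and the other $j$ are \emph{small}. The function $t^{-j}\chi_j(tZ)$ is holomorphic at $t=0$. For $j\ge1$ and $t=\eta=0$ it equals
\begin{equation}\label{small}
\chi_j^0(Z)=\sum_{l=1}^{j}Z\,q_l'(s_j)\prod_{l<i\le j}(Z-\gamma_i)+q_{j+1}'(s_j),
\end{equation}
where $q_l(\zeta)=\prod_{0\le i<l}W_i(\zeta-s_i)$ and $\gamma_i=W_i(s_i-s_j)$. Note that $\gamma_j=0$.

\begin{lem}\label{simple}
For $W=w$ and generic $s$, the $j$ roots of $\chi^0_j$ are simple and different from $\gamma_1,\dots,\gamma_m$.
\end{lem}

\begin{proof}
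For $i>j$ the number $\gamma_i$ depends on $s_i$ and $\chi_j^0$ does not. So we need only consider $\gamma_1,\dots,\gamma_j$. For $j=1$ the root is $-w_1(s_1-s_0)\ne0$.

Let $j\ge2$ and $\epsilon=s_j-s_{j-1}$. At $\epsilon=0$ formula \eqref{small} gives $\chi_j^0=Z\chi^0_{j-1}$. By induction, for small $\epsilon\neq0$ the $j-1$ roots close to those of $\chi_{j-1}^0$ have the required properties. The constant and linear coefficients of $\chi_j^0$ are $w_jq_j(s_j)$ and $q_j'(s_j)$. Hence the remaining root is $-w_j\epsilon+O(\epsilon^2)$. It differs from $\gamma_j=0$, from $\gamma_{j-1}=-w_{j-1}\epsilon$, and from $\gamma_1,\dots,\gamma_{j-2}$, which stay away from $0$.
\end{proof}

From now on $s$ lies in a small ball around a generic point. We mark the large eigenvalue at level $m$. The \emph{normalized ratio} of an eigenvalue $\lambda$ is $t\lambda/\mu$ if $\lambda$ is large, and $\lambda/\mu$ otherwise. By Lemma \ref{simple} the normalized ratios are nonvanishing holomorphic functions of $(t,s,W,\eta)$, also at $t=0$. At $t=0$ and at level $j$ they are
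\begin{equation}\label{ratios}
W_l\Big(\frac{s_l}{s_j}-1\Big)\quad\text{for }G_l,\qquad
-\frac{W_0}{s_j}\big(1+\eta(s_j-s_0)\big)\quad\text{for the large eigenvalue.}
\end{equation}
If also $\eta=0$, those of the small eigenvalues are $Z/s_j$, where $\chi_j^0(Z)=0$.

Let $R=(R_0,\dots,R_m)$ be the normalized ratios of the marked eigenvalues. At $t=0$,
\[
R_j=W_m\Big(\frac{s_m}{s_j}-1\Big)\quad(j<m),\qquad
R_m=-\frac{W_0}{s_m}\big(1+\eta(s_m-s_0)\big).
\]
Thus we may take $(t,R,W,\eta)$ as coordinates. The \emph{gradient} of a function will mean its vector of partial derivatives with respect to $(W,\eta)$ in these coordinates, evaluated at $(t,W,\eta)=(0,w,0)$. From the last formulas,
\begin{equation}\label{ds}
\partial_\eta s_l=s_l(s_m-s_0),\qquad \partial_{W_i}s_l=0\quad(0<i<m),
\end{equation}
and $\partial_{W_0}s_l$, $\partial_{W_m}s_l$ are rational functions of $s$, homogeneous of degree one.

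\begin{lem}\label{gradients}
\begin{enumerate}
\item At level $0$, the normalized ratios of the $m$ unmarked eigenvalues have linearly independent gradients.
\item At any level, the normalized ratio of an unmarked eigenvalue has nonzero gradient.
\item Let $j<l<m$. At level $j$, the quotient of the normalized ratio of an eigenvalue of the restriction to $D_{l-1}$ by that of $G_l$ has nonzero gradient.
\end{enumerate}
\end{lem}

\begin{proof}
We use \eqref{ratios} and \eqref{ds}. For $j<l<m$, the ratio of $G_l$ has nonzero $W_l$-derivative, while the other ratios at level $j$ have zero $W_l$-derivative. The logarithmic $\eta$-derivative of the ratio of the large eigenvalue is $s_j-s_m$, which is nonzero for $j<m$. This proves (1), (3), and (2) except for the small eigenvalues.

Suppose that $m\ge2$. By \eqref{small},
\[
\chi_j^0(Z)=W_0Z\prod_{1<i\le j}(Z-\gamma_i)+W_1\widetilde\chi(Z),
\]
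where neither the first term nor $\widetilde\chi$ involves $W_1$. By Lemma \ref{simple} the first term does not vanish at a root of $\chi^0_j$, so $\widetilde\chi$ does not vanish there either. Since $\partial_{W_1}s=0$, each root has nonzero $W_1$-derivative. If $m=1$, the only small eigenvalue has ratio $-W_1R_0/(W_1+R_0)$, and its $W_1$-derivative is again nonzero.
\end{proof}

\subsection{Independence of the ratios}
We return to the polynomials $A$ and $G_j$, and put
\[
g_{ji}=a_i(1+ts_{ji}).
\]
Here $a=(a_1,\dots,a_N)$ lies in a small ball on which its entries are distinct and nonzero, each $\mathbf s_i=(s_{0i},\dots,s_{mi})$ lies in the ball chosen above, and $t\ne0$ is small. We call $\{p_{0i},\dots,p_{mi}\}$ the $i$-th \emph{cluster}.

Let $T_{ih}=a_i/(a_i-a_h)$, so that $T_{ih}+T_{hi}=1$. For $b=a_i(1+t\zeta)$ and bounded $\zeta$ we have
\begin{align*}
A&=c_i\,t\zeta\, e^{\eta_i\zeta}(1+O(t^2)),\\
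G_l&=-c_i\,tW_{li}(\zeta-s_{li})\,e^{\eta_i\zeta}(1+O(t^2)),
\end{align*}
where $c_i=a_i\prod_{h\ne i}(a_i-a_h)$ and
\begin{equation}\label{effective}
\eta_i=t\sum_{h\ne i}T_{ih},\qquad W_{li}=w_l\Big(1+t\sum_{h\ne i}s_{lh}T_{hi}\Big).
\end{equation}
All error terms are holomorphic in the parameters. The factors $a_i$ and $c_i$ are removed by rescaling $b$, the $v_l$ and time, and this does not change ratios of eigenvalues. Therefore the normalized ratios of the $i$-th cluster agree up to $O(t^2)$ with those of the model \eqref{model}, taken with $s=\mathbf s_i$ and with the parameters \eqref{effective}. At $p_*$ the quotients of the eigenvalues by $\mu$ are
\[
\rho_l=\frac{G_l(0)}{A(0)}=-w_l\prod_i(1+ts_{li}),\qquad 0\le l\le m,
\]
and $\rho_m=k_{p_*}$. In particular item (1) of Proposition \ref{choice} holds.

The tuples $(a_i,g_{ji})$ satisfying that item, together with an ordering of the eigenvalues at each singular point, form a finite unramified cover of a Zariski open subset of $\C^{(m+2)N}$. Let $\Omega$ be the connected component which contains the family just described. It is a smooth irreducible variety, and the eigenvalues are regular functions on it. We say that functions $\Theta_1,\dots,\Theta_e$ on $\Omega$ are \emph{free} if their differentials, together with those of all the $k_p$, are linearly independent at the generic point.

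\begin{lem}\label{free}
Let $\Theta_1,\dots,\Theta_e$, with $e\le m(m+3)$, be functions each of which is a normalized ratio, or a quotient of two normalized ratios, at a point of a cluster. Suppose that at most $m+3$ clusters occur, and that the functions attached to any one cluster have linearly independent gradients in the model. Then, omitting the normalizing factors $t$, the functions $\Theta_1,\dots,\Theta_e,\rho_0,\dots,\rho_{m-1}$ are free.
\end{lem}

\begin{proof}
Let $\mathbf R_i$ be the vector of normalized marked ratios of the $i$-th cluster. For fixed small $t$, the functions $a_i,\mathbf R_i$ are local coordinates on $\Omega$. It suffices to show that, in these coordinates, the Jacobian matrix of
\[
(\Theta_1,\dots,\Theta_e,\log\rho_0,\dots,\log\rho_m)
\]
with respect to $a$ has rank $e+m+1$ somewhere.

Let $\sigma_i=(\sigma_{0i},\dots,\sigma_{mi})$ be the value of $\mathbf s_i$ at $t=0$. It is a locally invertible function of $\mathbf R_i$ alone. For a function $\Theta$ of the model put
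\[
L_\Theta(\sigma_i,\sigma_h)=\sum_{l=0}^m w_l\,\sigma_{lh}\,\partial_{W_l}\Theta-\partial_\eta\Theta ,
\]
the gradient being taken at $s=\sigma_i$. If $\Theta$ is attached to the $i$-th cluster, \eqref{effective} gives
\begin{equation}\label{expansion}
\Theta=(\text{terms independent of }a)+t\sum_{h\ne i}L_\Theta(\sigma_i,\sigma_h)\,T_{hi}+O(t^2).
\end{equation}
This applies also to $\Theta=s_{li}$, and it follows that
\[
\log\rho_l=(\text{terms independent of }a)+t^2\sum_{i<h}C_l(\sigma_i,\sigma_h)\,T_{ih}+O(t^3),
\]
where $C_l(\sigma_i,\sigma_h)=L_{s_l}(\sigma_h,\sigma_i)-L_{s_l}(\sigma_i,\sigma_h)$. By \eqref{ds}, $C_l$ is a sum of bihomogeneous terms of bidegrees $(2,0)$, $(1,1)$ and $(0,2)$. The first of these is $\sigma_{li}(\sigma_{mi}-\sigma_{0i})$. Hence $C_0,\dots,C_m$ are linearly independent functions.

We have $N=(m+3)+m(m+3)+2(m+1)$. So, among the indices of the clusters which do not occur, we can choose a set $H$ of $e$ indices and $m+1$ pairs $h_\nu<h_\nu'$, all disjoint. Consider the minor given by the variables $a_h$, $h\in H$, and $a_{h_0},\dots,a_{h_m}$. Divide its first $e$ rows by $t$ and the others by $t^2$, and put $t=0$. The result is rational in $a$. Multiply it by $\prod_\nu(a_{h_\nu}-a_{h'_\nu})^2$ and let each $a_{h_\nu}$ tend to $a_{h'_\nu}$. Only the last $m+1$ rows have poles along $a_{h_\nu}=a_{h'_\nu}$, and only in the column of $a_{h_\nu}$. Up to a nonzero factor, the limit is therefore
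\[
\det\Big(\frac{L_{\Theta_\alpha}(\sigma_{i(\alpha)},\sigma_h)}{(a_h-a_{i(\alpha)})^2}\Big)_{1\le\alpha\le e,\ h\in H}\cdot
\det\big(C_l(\sigma_{h_\nu},\sigma_{h'_\nu})\big)_{0\le l,\nu\le m},
\]
where $i(\alpha)$ is the cluster of $\Theta_\alpha$.

In each determinant, the columns are the values of one list of functions at independent arguments. Both lists are linearly independent. For the second we have just seen this. For the first, functions attached to different clusters have different poles in $a_h$, and functions attached to the same cluster are independent by the hypothesis on gradients. So neither determinant vanishes identically, and the minor is not identically zero.
\end{proof}

\subsection{Proof of Proposition \ref{choice}}
By Lemmas \ref{gradients} and \ref{free}, the following are free:
\begin{enumerate}
\item[(a)] each quotient $\lambda/\mu$ with $\lambda$ unmarked, and each quotient in item (3) with $l<m$;
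\item[(b)] the family of the $m$ unmarked quotients $\lambda/\mu$ at any one point of level $0$;
\item[(c)] the family of all unmarked quotients $\lambda/\mu$ at $p_{01},\dots,p_{0,m+3}$.
\end{enumerate}
If item (6) fails, then $G_1=Fv_0'/v_0+cv_0'$, where $c\in\C$ and $v_0$ is a monic divisor of $F$. For given $F$ this confines $G_1$ to finitely many lines. Hence there is a nonempty Zariski open set $\Omega'\subset\Omega$ on which item (6) holds and on which the linear independence expressed by (a), (b), (c) holds at every point.

The map $(k_p)_p$ is a submersion on $\Omega'$. Its image is constructible, so it contains a nonempty Zariski open set. Hence it contains a point whose coordinates are distinct positive integers. Let $\Omega''\subset\Omega'$ be the fiber over this point. It is a complex manifold, and each function or family in (a), (b), (c) defines a submersion on it.

By (a), items (2) and (3) hold on a dense open subset of $\Omega''$; the case $l=m$ of (3) follows from (2). The unmarked quotients at level $0$ are $F'/A,G_1/A,\dots,G_{m-1}/A$. So by (b), item (4) also holds on a dense open subset.

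It remains to prove (5). For $1\le i\le m+3$ let $\theta_i$ be the value of $(G_1,\dots,G_m,A)/F'$ at $g_{0i}$. It lies in the hyperplane
\[
H_i=\{z\in\C^{m+1}:z_m=k_{p_{0i}}z_{m+1}\},
\]
and by (c) the map $(\theta_i):\Omega''\to\prod H_i$ is a submersion. By Baire's theorem it is enough to show that $\Z^{m+1}+\sum\Z\theta_i$ is dense in $\C^{m+1}$ for a residual set of $(\theta_i)\in\prod H_i$. This is a $G_\delta$ condition, so we need only see that it holds on a dense set.

The $H_i$ are distinct and defined over $\R$. Hence $\im\theta_1,\dots,\im\theta_{m+1}$ is a basis of $\R^{m+1}$ on a dense open set. In that case $\Z^{m+1}+\sum_{i\le m+1}\Z\theta_i$ is a lattice, and only countably many nonzero real linear forms take integer values on it. None of them vanishes on both $H_{m+2}$ and $H_{m+3}$. So for a dense set of pairs $(\theta_{m+2},\theta_{m+3})$, none of them takes integer values at both vectors. By Kronecker's theorem the group is then dense. \qed

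\section{Invariant sets near the singularities of the divisor}

We fix $X_0$ as in Proposition \ref{choice}. In this section we choose the terms of higher degree.

Consider a Briot--Bouquet system
\begin{equation}\label{BB}
z\frac{dY}{dz}=\Phi(z,Y),\qquad \Phi(0,0)=0,\qquad
L=\frac{\partial\Phi}{\partial Y}(0,0)=\operatorname{diag}(\ell_1,\dots,\ell_e),
\end{equation}
with $\Phi$ holomorphic near $0\in\C\times\C^e$. Suppose that $\ell_1=k$ is a positive integer and that $\ell_2,\dots,\ell_e\notin\R$. Then there is a unique vector polynomial $P$ of degree less than $k$, with $P(0)=0$, such that
\[
\Phi(z,P(z))-zP'(z)=c\,z^k+O(z^{k+1})
\]
for some $c\in\C^e$. We call the first component $c_1$ of $c$ the \emph{resonant coefficient}.

\begin{lem}\label{local}
Let $K$ be a closed subset of a neighborhood of $0\in\C\times\C^e$. Suppose that $K$ is invariant by \eqref{BB}, that it accumulates at $0$, and that $K\cap\{z=0\}=\{0\}$.
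\begin{enumerate}
\item If no $\ell_i$ is real, then near $0$ the set $K$ is the graph of a holomorphic function $Y(z)$.
\item If $\ell_1=k$ is a positive integer and no other $\ell_i$ is real, then the resonant coefficient vanishes.
\end{enumerate}
\end{lem}

\begin{proof}
We use the maximum norm and work in a small region $|Y|\le\delta$. By hypothesis $Y\to0$ uniformly on $K$ as $z\to0$. So for very negative $r_0$, the leaves in $K$ cannot reach $|Y|=\delta$ over $0<|z|<e^{r_0}$. Putting $z=e^\tau$, each of them is parametrized by a solution $Y(\tau)$ defined on the whole half-plane $\re\tau<r_0$. Moreover
\[
M(r)=\sup_{\re\tau\le r}|Y(\tau)|\longrightarrow0\qquad\text{as }r\to-\infty .
\]
We will use the following consequence of the variation of constants formula. If $\ell\notin\R$, $h'=\ell h+g$, and $h$ and $g$ are bounded on a vertical line, then on that line
\begin{equation}\label{vertical}
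\sup|h|\le|\im\ell|^{-1}\sup|g|.
\end{equation}

(1) The difference $\Delta$ of two such solutions satisfies $|\Delta'-L\Delta|\le\varepsilon|\Delta|$ on $\re\tau=r$, where $\varepsilon\to0$ as $r\to-\infty$. By \eqref{vertical}, $\Delta=0$. So there is only one solution. In particular it is $2\pi i$-periodic, and it defines a holomorphic function of $z$ which extends to $z=0$.

(2) Replacing $Y$ by $Y-P(z)$, we have
\[
Y'=LY+cz^k+O\big(|z|^{k+1}+|z||Y|+|Y|^2\big).
\]
Estimate $Y_2,\dots,Y_e$ by \eqref{vertical}, and $Y_1(\tau)$ by integrating from $\tau+1$ to $\tau$. We obtain
\[
M(r)\le\big(e^{-k}+o(1)\big)M(r+1)+O(e^{kr})\qquad\text{as }r\to-\infty .
\]
By iteration, $M(r)=O(e^{(k-1/4)r})$. Consequently, on the line $\re\tau=r$,
\[
\big(e^{-k\tau}Y_1\big)'=c_1+O(e^{r/2}).
\]
The function $e^{-k\tau}Y_1$ is bounded on this line. Averaging over long segments gives $c_1=O(e^{r/2})$, and so $c_1=0$.
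\end{proof}

Let $X$ be admissible and let $p$ be a singular point of $\G$. Dividing \eqref{chart} by $\dot\xi/\xi$ and making an affine change in $(b,v)$, we obtain near $p$ a system \eqref{BB} with $z=\xi$. By Proposition \ref{choice}, it has $\ell_1=k_p$ and no other real $\ell_i$. Its resonant coefficient $c_p$ is a polynomial in the coefficients of $X_1,\dots,X_{k_p}$. This polynomial is not constant. Indeed, with $k=k_p$, adding to $X_k$ the field
\[
e_0\,x^{N+k}\frac{\partial}{\partial y}+\sum_{j=1}^m e_j\,x^{w_j+\kappa+k}\frac{\partial}{\partial u_j}
\]
leaves $P$ unchanged and adds to $c$, in the coordinates $(b,v)$, the arbitrary vector $(e_0,\dots,e_m)/\mu$.

We need one more condition. Let $\varphi(b)$ be the coefficient of $\xi$ in $\dot v_m$ along $v=0$ in \eqref{chart}. It is determined by $X_1$, and it can be any polynomial of degree at most $w_m+N$. Since $N>1$, a generic $X_1$ satisfies
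\begin{equation}\label{nonsplit}
\varphi\ne F\psi'+(A-G_m)\psi\quad\text{for all polynomials $\psi$ with }\deg\psi\le w_m+1 .
\end{equation}

\begin{defn}
An admissible germ is \emph{good} if it satisfies \eqref{nonsplit} and $c_p\ne0$ for every singular point $p$ of $\G$.
\end{defn}

Let $\bar k=\max_p k_p$. We have shown that being good is a nonempty Zariski open condition on $(X_1,\dots,X_{\bar k})$. Fix a good polynomial vector field $X^*=X_0+\dots+X_{\bar k}$, and put $d=w_m+\kappa+\bar k$. A monomial vector field of ordinary degree greater than $d$ has weighted degree greater than $\kappa+\bar k$. So every germ with the same $d$-jet as $X^*$ is good.

In Sections \ref{sectrace} and \ref{secproof}, $X$ is a good germ, and $V$ is an open neighborhood of $0$ on which $X$ is defined and has no other zero.

\section{The trace of an invariant set on the divisor}\label{sectrace}

Denote the weighted action of $\C^*$ on $\C^n$ by $t\cdot z$. Let $\I\subset V$ be a closed invariant set which accumulates at $0$.

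\begin{defn}
The \emph{trace} $\I_D$ of $\I$ is the image in $D$ of the set of nonzero limits of sequences $t_\nu^{-1}\cdot z_\nu$, where $z_\nu\in\I$, $t_\nu\in\C^*$ and $t_\nu\to0$.
\end{defn}

The trace is compact and nonempty. It is invariant by $\G$, because the rescalings of $X$ converge locally uniformly to $X_0$. In the chart \eqref{chart}, it is the intersection of $\{\xi=0\}$ with the closure of $\I\cap\{x\ne0\}$.

\begin{prop}\label{line}
The trace $\I_D$ contains the line $D_0$.
\end{prop}

For the proof we first exclude certain algebraic curves.

\begin{lem}\label{nocurve}
Let $l\ge1$. There is no irreducible invariant algebraic curve $\Gamma\subset D_l$ which meets $D_{l-1}$ only at singular points of $\G$ and which is smooth and transverse to $D_{l-1}$ at these points.
\end{lem}

\begin{proof}
Suppose that $\Gamma$ exists. It is not contained in $\{x=0\}$, so $b$ and the $v_j$ are rational functions on its normalization. The function $b$ is not constant, for otherwise \eqref{chart} would force all $v_j$ to be constant. The zeros of $v_l$ are simple and lie at singular points in $D_{l-1}$. Hence the degree $q$ of $v_l$ satisfies
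\[
q\le lN+1=w_l+l<2w_l .
\]

Consider a point of $\Gamma$ with $x=0$. It is a regular point of $\G$, so $u_l\ne0$ there. Along an orbit of $X_0$ over a branch of $\Gamma$ at this point, $x$ vanishes but is not identically zero. As $\dot x=x^NA(b)$, the function $b$ cannot be bounded on the branch. So the poles of $b$ are exactly the points over $x=0$. At these points $b^{w_l}/v_l=y^{w_l}/u_l$ is finite. Therefore $w_l\deg b\le q$.

It follows that $\deg b=1$, that the $v_j$ are polynomials in $b$, and that $v_l$ has $q\ge w_l$ simple roots. The invariance of $\Gamma$ gives
\[
(F+v_1)\,v_l'=G_l\,v_l .
\]
Thus $F+v_1$ has degree $N+1$ and is divisible by $v_l$, so that $w_l\le q\le N+1$. Since $w_1=N$ and $w_2=2N-1$, we have $l=1$. Then $v_1$ has degree $N$ or $N+1$ and divides $F$. This contradicts item (6) of Proposition \ref{choice}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{line}]
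A singular point $p$ cannot be isolated in $\I_D$. Otherwise Lemma \ref{local}(2), applied to the closure of $\I\cap\{x\neq0\}$ in the chart, would give $c_p=0$. So $\I_D$ contains regular points.

Let $l$ be the least index such that $\I_D\cap D_l$ contains a regular point. If $l=0$ we are done, since the regular points of $D_0$ form one leaf. Suppose that $l\ge1$, and let $\J$ be the closure of the set of regular points of $\I_D\cap D_l$. Then $\J\cap D_{l-1}$ consists of singular points. At each of them we apply Lemma \ref{local}(1) inside $D_l$, with $z=v_l$. Its hypothesis holds by item (3) of Proposition \ref{choice}. We conclude that near $D_{l-1}$ the set $\J$ is a finite union of disjoint smooth discs transverse to $D_{l-1}$.

We now show that $\J$ contains an algebraic curve. The affine space
\[
E=\{u_l=1,\ u_{l+1}=\dots=u_m=0\}\simeq\C^{l+1}
\]
is a finite branched cover of $D_l\setminus D_{l-1}$. On $E$ the foliation is defined by the polynomial vector field
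\[
X'=X_0-w_l^{-1}x^\kappa\beta_l(y/x)\,\mathcal E ,
\]
which has finitely many zeros there. The preimage $\J'\subset E$ of $\J$ is closed and invariant. Outside a compact set it consists of finitely many punctured discs, on which the coordinates are meromorphic functions of $1/x$.

Let $P$ be a polynomial on $E$ which vanishes at the zeros of $X'$ and tends to $0$ at each puncture. We claim that $P=0$ on $\J'$. Otherwise the set where $|P|$ attains its maximum on $\J'$ is compact, nonempty and contains no zero of $X'$. By the maximum principle it is invariant. But then the euclidean norm attains a maximum on a nonconstant orbit, which is impossible.

On polynomials of degree at most $e$, the hypotheses of the claim amount to $O(e)$ linear conditions. So the restrictions of these polynomials to $\J'$ form a space of dimension $O(e)$, and the Zariski closure of $\J'$ has dimension at most one. A nonconstant orbit in $\J'$ is therefore an irreducible algebraic curve with finitely many points removed. The closure of its image in $D_l$ is contained in $\J$, and this contradicts Lemma \ref{nocurve}.
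\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}\label{secproof}

\subsection{The holonomy of the invariant line}
The set $\Lambda=\{\xi=0,\ v=0,\ F(b)\ne0\}\subset D_0$ is a leaf of \eqref{chart}. Fix $b_0$ with $F(b_0)\ne0$, and take the transversal $\Sigma=\{b=b_0\}$ with coordinates $(v_1,\dots,v_m,\xi)$. Let $\mathcal H\subset\operatorname{Diff}(\Sigma,0)$ be the holonomy group of $\Lambda$. Its group $\mathcal H_1$ of linear parts is the monodromy group of the variational system
\begin{equation}\label{variational}
\begin{aligned}
F\,\frac{dv_j}{db}&=G_jv_j+v_{j+1}+\varphi_j\,\xi\qquad(j<m),\\
F\,\frac{dv_m}{db}&=G_mv_m+\varphi\,\xi,\qquad\qquad F\,\frac{d\xi}{db}=A\,\xi ,
\end{aligned}
\end{equation}
where the $\varphi_j$ are polynomials in $b$. Thus $\mathcal H_1$ is upper triangular. Denote by $\delta(g)$ the diagonal of the linear part of $g\in\mathcal H$. By item (5) of Proposition \ref{choice}, $\delta(\mathcal H)$ is dense in $(\C^*)^{m+1}$.

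\begin{lem}\label{subspace}
A linear subspace of $T_0\Sigma$ which is invariant by a subgroup of finite index of $\mathcal H_1$, and is not contained in $\{\xi=0\}$, is equal to $T_0\Sigma$.
\end{lem}

\begin{proof}
The Zariski closure of $\mathcal H_1$ maps onto the diagonal torus with unipotent kernel, so it is connected. Hence the subspace $S$ is invariant by all of $\mathcal H_1$.

Let $0=E_0\subset\dots\subset E_{m+1}=T_0\Sigma$ be the standard flag. We claim that for $1\le j\le m$ the line $E_j/E_{j-1}$ has no invariant complement in $E_{j+1}/E_{j-1}$. Granting this, if $S\cap E_{j+1}$ maps onto $E_{j+1}/E_j$, then it maps onto $E_{j+1}/E_{j-1}$, and so $S\cap E_j$ maps onto $E_j/E_{j-1}$. The lemma follows by descending induction.

By \eqref{variational}, the slope of an invariant complement would be a single-valued holomorphic function $\psi$ on $\Lambda$ with
\[
F\psi'+(G_{j+1}-G_j)\psi=1\quad(j<m),\qquad
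F\psi'+(A-G_m)\psi=\varphi\quad(j=m).
\]
The roots of $F$ are regular singular points, so $\psi$ is meromorphic there. A pole would make $(G_j-G_{j+1})/F'$, respectively $(k_p-1)A/F'$, a negative integer. Items (4) and (2) of Proposition \ref{choice} exclude this. So $\psi$ is a polynomial. It is not zero, since $\varphi\ne0$ by \eqref{nonsplit}.

Let $cb^e$ be the leading term of $\psi$. The coefficient of $b^{N+e}$ on the left side is $-(e+\kappa)c$ in the first equation, which is impossible. In the second it is $(w_m+1-e)c$. As $\deg\varphi\le w_m+N$, this gives $e\le w_m+1$, contrary to \eqref{nonsplit}.
\end{proof}

By density, there is $f\in\mathcal H$ such that $\delta(f)=(\alpha_1,\dots,\alpha_{m+1})$ satisfies
\begin{equation}\label{order}
1>|\alpha_1|>|\alpha_2|>\dots>|\alpha_{m+1}|>|\alpha_1|^2 .
\end{equation}
This is a contraction without resonances. By Poincar\'e's theorem there are coordinates $z=(z_1,\dots,z_{m+1})$ on $(\Sigma,0)$ in which $f$ is the diagonal linear map $\delta(f)$. The eigenvectors of $f$ are adapted to the standard flag, so $\mathcal H_1$ is still upper triangular, with the same diagonals. The hypersurface $\{\xi=0\}$ is invariant by $f$ and tangent to $\{z_{m+1}=0\}$. Since there are no resonances, the two coincide.

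For every $g\in\mathcal H$ we have
\begin{equation}\label{renorm}
f^{-\nu}\circ g\circ f^{\nu}\longrightarrow\delta(g)\qquad\text{as }\nu\to+\infty,
\end{equation}
uniformly on compact subsets of $\C^{m+1}$. Indeed, by \eqref{order}, the linear entry in position $(i,j)$ with $i<j$ is multiplied by $(\alpha_j/\alpha_i)^\nu\to0$, and the nonlinear part is $O(|\alpha_1^2/\alpha_{m+1}|^{\nu})$.

Fix a polydisc $\Delta\subset\Sigma$ centered at $0$ in the coordinates $z$. Put $\Delta^*=\Delta\setminus\{\xi=0\}$. If $\Delta$ is small, we can regard $\Delta^*$ as a transversal to $\F$ in $V$, and $f$ is realized on $\Delta^*$ by paths in the leaves of $\F$ in $V$. Each $g\in\mathcal H$ is realized in $V$ on some smaller polydisc. Since $f$ contracts $\Delta$ to the origin, we obtain:
\begin{itemize}
\item[($*$)] if $z\in\Delta^*$ and $\delta(g)z\in\Delta$, then for large $\nu$ the points $z$ and $f^{-\nu}gf^\nu(z)$ lie on the same leaf of $\F$ in $V$.
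\end{itemize}
The lower bound on $\nu$ is locally uniform in $z$.

\begin{prop}\label{full}
Every closed invariant set $\I\subset V$ which accumulates at $0$ contains $\Delta^*$.
\end{prop}

\begin{proof}
Let $K$ be the closure of $\I\cap\Delta^*$ in $\Delta$. By Proposition \ref{line} the trace of $\I$ contains the center of $\Delta$. Using a flow box of \eqref{chart} at that point, we see that $0\in K$.

By ($*$), \eqref{renorm} and the density of $\delta(\mathcal H)$, if $z\in K$, $\delta\in(\C^*)^{m+1}$ and $\delta z\in\Delta$, then $\delta z\in K$. Hence $K$ is the intersection of $\Delta$ with a nonempty union of coordinate subspaces, none of them contained in $\{\xi=0\}$. The germ of $K$ is invariant by $\mathcal H$. So its tangent cone, which is this union, is invariant by $\mathcal H_1$, and a subgroup of finite index preserves each component. By Lemma \ref{subspace}, $K=\Delta$. Since $\I\cap\Delta^*$ is closed in $\Delta^*$, the result follows.
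\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $U'=\operatorname{Sat}_\F(\Delta^*)$ be the union of the leaves in $V$ which meet $\Delta^*$. It is open. Its complement $V\setminus U'$ is closed, invariant and disjoint from $\Delta^*$. By Proposition \ref{full} the complement does not accumulate at $0$. Hence $U'\cup\{0\}$ is an open neighborhood of $0$. By the same proposition, every closed invariant set which accumulates at $0$ contains $U'\cup\{0\}$. \qed

\subsection{Proof of Theorem \ref{main2}}
A leaf which accumulates at $0$ meets $U'$, so it is contained in $U'$. Conversely, the leaf through $z\in\Delta^*$ contains the points $f^\nu(z)$, and these tend to $0\in\C^n$. Thus $U=U'$, which proves (1). The closure in $V$ of a leaf of $U$ is invariant and accumulates at $0$, so it contains $U$. This proves (2).

Let $\phi$ be the characteristic function of a measurable invariant subset of $U$, restricted to $\Delta^*$. For $g\in\mathcal H$, by ($*$) we have $\phi\circ f^{-\nu}gf^\nu=\phi$ on any compact subset of $\Delta^*\cap\delta(g)^{-1}\Delta$, for large $\nu$. The convergence in \eqref{renorm} holds in the $C^1$ topology, so the left side tends to $\phi\circ\delta(g)$ in $L^1_{\rm loc}$. Hence
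\[
\phi\circ\delta=\phi\quad\text{almost everywhere on }\Delta\cap\delta^{-1}\Delta
\]
for a dense set of $\delta\in(\C^*)^{m+1}$. By continuity in $L^1_{\rm loc}$ this holds for every $\delta$. By Fubini's theorem, $\phi(z)=\phi(z')$ for almost every $(z,z')\in\Delta\times\Delta$. So $\phi$ is constant almost everywhere. The saturation of a null subset of $\Delta^*$ is null, and (3) follows. \qed

\section{Local minimal sets}

We finish by restating the results in terms of germs of sets.

\begin{defn}
An \emph{invariant germ} is the germ at $0$ of a closed invariant subset of some neighborhood of $0$ which accumulates at $0$. It is \emph{minimal} if it contains no other invariant germ.
\end{defn}

In dimension two, by \cite{CR}, every minimal invariant germ is a separatrix or a nodal separator. Theorem \ref{main} gives the following.

\begin{cor}
For every $n\ge3$ there is an isolated singularity of a polynomial vector field on $\C^n$ whose only invariant germ is $(\C^n,0)$. In particular the whole space is a minimal invariant germ. Such a singularity lies on no proper invariant germ of real or complex analytic set of positive dimension, and every germ of continuous first integral is constant.
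\end{cor}

Separatrices and nodal separators are made of leaves along which one can travel to the singularity. This part of the theorem of \cite{CR} remains true in every dimension. It is an elementary consequence of the maximum principle, and we include it to show how much survives.

\begin{prop}
Let $X$ be any holomorphic vector field on $V\subset\C^n$ vanishing only at $0$, and let $\I\subset V$ be a closed invariant set which accumulates at $0$. Then some leaf in $\I$ contains a path which tends to $0$.
\end{prop}

\begin{proof}
We use the euclidean norm. Let $\{|z|\le r_0\}\subset V$, let $r_j=2^{-j}r_0$, and let $\phi_\tau$ be the flow of $X$. Fix $j\ge1$ and take $\varepsilon>0$ small. On the shell $r_{j+1}\le|z|\le r_j$ the function
\[
\max_{|\tau|\le\varepsilon}|\phi_\tau(z)|-|z|
\]
is continuous, and it is positive by the maximum principle. So it has a positive lower bound. By concatenating a bounded number of flow segments, any point of the shell can be joined inside its leaf to the sphere $|z|=r_j$. The path has length at most $C_j$ and lies in $\delta_j\le|z|\le r_j$, where $C_j$ and $\delta_j>0$ depend only on $j$.

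The set $\I$ has points in infinitely many shells. Concatenating these paths and reversing them, we obtain for each $J$ a path $\gamma_J:[1,J]\to\I$ contained in a leaf. On $[j,j+1]$ it is $C_j$-Lipschitz and satisfies $\delta_j\le|\gamma_J|\le r_j$. By Ascoli's theorem a subsequence converges locally uniformly to a path $\gamma:[1,\infty)\to\I\setminus\{0\}$. Looking in flow boxes we see that $\gamma$ lies in one leaf, and it tends to $0$.
\end{proof}

By Theorem \ref{main2}, when $n\ge3$ it may happen that every leaf obtained in this way is dense in a neighborhood of the singularity.

\end{document}
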